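# McKean's breakdown criterion holds for the b-family for every b > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which initial data give global solutions of the b-family $m_t+um_x+bu_xm=0$, $m=u-u_{xx}$, for every $b>1$. A solution breaks down in finite time if and only if some positive initial momentum lies to the left of some negative initial momentum. This holds on the line, on the circle, and with linear dispersion. Within the family, the criterion was known only in the integrable cases $b=2,3$, for data in $H^s$ with $s>5/2$. Our proof does not use integrability. It covers $s\ge2$ for all $b>1$, and the whole well-posedness range $s>3/2$ for $1<b\le2$, which is new even for the Camassa–Holm equation. For $b\ge2$ it also gives an explicit local bound on the lifespan.

## 1. Introduction

The Holm–Staley b-family is

$$m_t+um_x+bu_xm=0,\qquad m=u-u_{xx}. \tag{1}$$

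Its integrable members are the Camassa–Holm equation (CH, $b=2$) and the Degasperis–Procesi equation (DP, $b=3$).

We take $u_0$ in $\kappa+H^s(\mathbb R)$, $\kappa\in\mathbb R$, or in $H^s$ of a circle of any length, with $s>3/2$. The background $\kappa$ accounts for linear dispersion: a Galilean change of variables turns it into additional terms $k_1u_x+k_2u_{xxx}$ in (1), with $k_1+k_2=b\kappa$.

We use the standard local theory [12, 13, 17]. There is a unique maximal solution on an interval $[0,T)$, continuous in $H^s$ and $C^1$ in $H^{s-1}$ (after subtracting $\kappa$). If $T<\infty$, then $\|u(t)\|_{W^{1,\infty}}$ is unbounded.

The work of Li, Yu and Zhu [1], together with [2, 3, 4], marks the limits of local well-posedness in Besov spaces. We address the global question: *for which data is $T=\infty$?*

### Previous results

- For CH, McKean [5] proved that $T<\infty$ exactly when $m_0(x)>0>m_0(y)$ for some $x<y$. Another proof is in [6]. Luo, Ye and Yin [7] removed the assumption $m_0\in L^1$, for $s>5/2$. Liu, Luo and Yin [9] treated the periodic and dispersive cases, also for $s>5/2$.
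- For DP on the line, with $\kappa=0$ and $s>5/2$, the same criterion was proved recently by Luo, Ye and Yin [8]. They raise the problem of a classification at lower regularity.
- Related criteria are known for the integrable Novikov, μCH and μDP equations [10, 11].
- For $b>1$ with $b\notin\{2,3\}$, we know only of sufficient conditions for blow-up or for global existence [12–15]. They involve symmetry, special sign patterns or a steep slope, often for a restricted range of $b$.

### New results

**Theorem 1.** *Let $b>1$ and $s>3/2$. If $b>2$, assume also that $m_0\in L^1_{\rm loc}$, which is automatic for $s\ge2$. Then $T=\infty$ if and only if there is $x_*\in[-\infty,\infty]$ such that, as a distribution,*

$$m_0\le0\ \text{ on }(-\infty,x_*),\qquad m_0\ge0\ \text{ on }(x_*,\infty). \tag{G}$$

On the circle, (G) says that $m_0$ has one sign. For $\kappa\ne0$ it says that $\kappa m_0\ge0$.

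The threshold $b>1$ is sharp. A nonzero $u_0\in C_c^\infty(\mathbb R)$ has $\int e^{\pm x}m_0=0$, so it violates (G) and blows up for every $b>1$. For $0<b\le1$ every such datum is global, because $\|m\|_{L^{1/b}}$ is conserved and controls $\|u\|_{W^{1,\infty}}$.

Throughout, put

$$\beta=b-1,\qquad \psi(r)=\sinh^{2\beta}(r/2),\qquad M_0(x)=\int_0^xu_0-u_0'(x).$$

The function $M_0$ is a continuous primitive of $m_0$. Integrals against differentials of continuous functions are defined by integration by parts.

**Theorem 2.** *Let $b\ge2$, $s>3/2$ and $x_1<x_0<x_2$. Define*

$$A_-(x)=\frac{\int_{x_1}^x\psi(y-x_1)\,dM_0(y)}{\psi(x-x_1)},\qquad A_+(x)=-\frac{\int_x^{x_2}\psi(x_2-y)\,dM_0(y)}{\psi(x_2-x)}.$$

*Suppose that $A_-\ge0$ on $(x_1,x_0]$, that $A_+\ge0$ on $[x_0,x_2)$, and that $A_*=\min\{A_-(x_0),A_+(x_0)\}>0$. Then*

$$T\le\frac{2}{\beta A_*}\left(\frac12\coth\frac{x_0-x_1}2+\frac12\coth\frac{x_2-x_0}2\right)^{\beta}.$$

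This bound does not depend on the data outside $[x_1,x_2]$.

Our estimates also show that the failure of local theory in critical spaces, found in [2] near the zero datum, occurs near every smooth datum and for every $b>1$.

**Corollary 3.** *Let $b>1$, $1\le p\le\infty$, $1<r\le\infty$, $v\in H^\infty(\mathbb R)$ and $\varepsilon>0$. There is $\varphi\in C_c^\infty$ with $\|\varphi\|_{B^{1+1/p}_{p,r}}<\varepsilon$ such that $v+\varphi$ has lifespan less than $\varepsilon$.*

We do not classify data with $m_0\notin L^1_{\rm loc}$ when $b>2$. Nor do we claim that $u$ stays bounded at breakdown when $b\ne2,3$.

### Method

The slope $u_x$ solves a Riccati equation along characteristics. Its use through the flow Jacobian goes back to McKean [5] and Preston [11]. We study other solutions of the same Riccati equation, chosen to be $C^1$ in space.

For $b\ge2$, identity (11) below gives a maximum principle for them. For $b\le2$, the main tool is inequality (14). It localizes and extends the monotonicity of $e^x(u-u_x)$ along CH characteristics [5, 16]. Following a spatial extremum in time, as we do in Lemma 9, is a device of Constantin and Escher [18].

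## 2. Lagrangian identities

Periodic solutions are regarded as solutions on $\mathbb R$. Equation (1) reads

$$u_t+uu_x=-P_x,\qquad P-P_{xx}=\tfrac b2u^2+\tfrac{3-b}2u_x^2,$$

where $u\in C^1$ and $P,P_x,P_{xx}$ are continuous. It is invariant under the *reflection* $u(t,x)\mapsto-u(t,-x)$.

Let $q(t,\xi)$ be the flow of $u$, with $q(0,\xi)=\xi$, and let $J=q_\xi>0$. In Sections 2–5 all functions are evaluated along the flow and regarded as functions of $(t,\xi)$. A dot means $\partial_t$ at fixed $\xi$, and we write $f_x=f_\xi/J$ and $dx=J\,d\xi$. Thus

$$\dot J=u_xJ,\qquad (f_x)^{\cdot}=(\dot f)_x-u_xf_x.$$

Differentiating $u=u_0-\int_0^tP_x$ in $\xi$ gives

$$(u_x)^{\cdot}=V-\tfrac\beta2u_x^2,\qquad V=\tfrac b2u^2-P,\qquad V_x=buu_x+\dot u. \tag{2}$$

**Momentum.** Let $dM=u\,dx-du_x$, where $d$ is the differential in $\xi$. By (2),

$$d\dot M=\tfrac\beta2\,d(u_x^2-u^2). \tag{3}$$

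Also by (2), $u_x$ is a $C^1$ function of $(t,\xi,u_0'(\xi))$. So on any interval where $M_0$ has bounded variation, the same is true of $M$, locally uniformly in $t$. There (3) reads $d\dot M=-\beta u_x\,dM$, and hence

$$dM=J^{-\beta}dM_0. \tag{4}$$

**Weighted momenta.** For labels $a<\xi<a'$ set

$$r_-=q(\xi)-q(a),\qquad r_+=q(a')-q(\xi),\qquad c_\pm=\coth(r_\pm/2),$$

$$A_-=\frac1{\psi(r_-)}\int_a^\xi\psi(r_-)\,dM,\qquad N_-=\frac1{\sinh r_-}\int_a^\xi\sinh r_-\,dM.$$

Define $A_+$ and $N_+$ in the same way, using $r_+$ and $-\int_\xi^{a'}$. Integration by parts gives

$$N_-\sinh r_-=u\cosh r_--u_x\sinh r_--u_a,$$

where $u_a=u(t,q(t,a))$. From this and its reflection,

$$\dot c_\pm=\mp u-(u_x+N_\pm)c_\pm. \tag{5}$$

**Comparison slopes.** On an interval of labels, let $\omega_0\ge0$ be continuous and let $\theta_0$ be $C^1$, with

$$d\omega_0+\beta\theta_0\omega_0\,d\xi=dM_0. \tag{6}$$

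Define

$$S=\int_0^tJ^{-\beta},\quad \rho=1+\tfrac\beta2\omega_0S,\quad \omega=\frac{\omega_0J^{-\beta}}\rho,\quad h=u_x+\omega,\quad Y=J\rho^{2/\beta}.$$

Then $\dot\rho=\frac\beta2\omega\rho$ and $\dot Y=hY$. Let $\theta$ and $G$ solve the linear equations

$$\dot\theta=u-(u_x+\tfrac\beta2\omega)\theta,\qquad \dot G=u-hG,\qquad \theta|_{t=0}=G|_{t=0}=\theta_0. \tag{7}$$

**Lemma 4.** *The functions $h,Y,G$ are $C^1$ in $\xi$, and*

$$u-h_x=\beta\omega\theta. \tag{8}$$

*The function $E=G_x+\frac12(G^2-1)$ satisfies*

$$\dot E+(h+u_x)E=\omega\left[\beta\theta G-\tfrac12G^2-\tfrac12\right]. \tag{9}$$

*If $\omega_0(\xi)>0$ and $Y(t,\xi)\le Y_*$ for all $t<T$, then*

$$T\le\frac{2Y_*^\beta}{\beta\,\omega_0(\xi)}. \tag{10}$$

*Proof.* We have $\dot\omega=-\beta u_x\omega-\frac\beta2\omega^2$, so $\dot h=V-\frac\beta2h^2$. By (6), $h|_{t=0}$ is $C^1$, with derivative $u_0-\beta\omega_0\theta_0$. Differentiable dependence on parameters gives the stated regularity.

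By (2), the function $n=u-h_x$ solves

$$\dot n=\beta\omega u-(bu_x+\beta\omega)n.$$

The function $\beta\omega\theta$ solves the same equation with the same initial value. This proves (8).

Differentiating (7) gives $\dot E=u_x+nG-(h+u_x)G_x-hG^2$. Substituting $G_x=E-\frac12(G^2-1)$ gives (9).

Finally, $(1/\rho)^{\cdot}=-\frac\beta2\omega_0Y^{-\beta}$, while $1/\rho$ starts at $1$ and stays positive. This proves (10). ∎

## 3. Breakdown for b ≥ 2

By (7), the difference $\theta-G$ satisfies

$$(\theta-G)^{\cdot}=-u_x(\theta-G)+\omega(G-\tfrac\beta2\theta).$$

Hence

$$(\partial_t+h+u_x)(\theta-G)^2=\omega\left[(1-\beta)\theta^2+\beta\theta G-G^2\right].$$

Subtract this from (9). For $\mathcal E=G_x+\frac12(G^2-1)-(\theta-G)^2$ we obtain

$$\dot{\mathcal E}+(h+u_x)\mathcal E=\omega\left[\tfrac12(G^2-1)+(b-2)\theta^2\right]. \tag{11}$$

**Proof of Theorem 2.** On $(x_1,x_0]$ take $\omega_0=A_-|_{t=0}\ge0$ and $\theta_0=\coth\frac{\xi-x_1}2$. Then (6) holds and $\mathcal E|_{t=0}=0$.

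We claim that $G>1$. Since $\omega_0$ is bounded, the formula

$$G=Y^{-1}\Big(\theta_0+\int_0^tYu\Big)$$

shows that $G\to+\infty$ as $\xi\downarrow x_1$, locally uniformly in $t<T$. So if the claim fails, there is a first time $t_1>0$ at which $G$ takes the value $1$.

On $[0,t_1]$ the right side of (11) is nonnegative, so $\mathcal E\ge0$. At time $t_1$ this gives

$$(G-1)_x\ge-\tfrac12(G+1)(G-1).$$

Since $G>1$ near $x_1$, Grönwall's inequality in $x$ gives $G>1$ on all of $(x_1,x_0]$. This contradiction proves the claim.

Apply the claim and its reflection at the label $x_0$. We get slopes $h_\pm$, with $\omega_0=A_\pm(x_0)$, and functions $G_\pm>1$ such that

$$\dot G_-=u-h_-G_-,\qquad \dot G_+=-u-h_+G_+.$$

Since $\omega$ increases with $\omega_0$, the function $h=\min(h_-,h_+)$ is the slope with $\omega_0=A_*$. Adding the two equations gives

$$(G_-+G_+)^{\cdot}\le-h(G_-+G_+).$$

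Therefore

$$2Y\le Y(G_-+G_+)\le\coth\frac{x_0-x_1}2+\coth\frac{x_2-x_0}2.$$

Now apply (10). ∎

**Necessity of (G) for $b>2$.** If $m_0\in L^1_{\rm loc}$ violates (G), it has Lebesgue points $x_1<y$ with $m_0(x_1)>0>m_0(y)$. By the Lebesgue point property, $A_->0$ on a maximal interval $(x_1,z)$ with $z>x_1$.

In this interval, $m_0<0$ on a set of positive measure. If $z=\infty$, this follows from the choice of $y$. If $z<\infty$, it follows from $A_-(z)=0$.

Choose a Lebesgue point $x_2\in(x_1,z)$ with $m_0(x_2)<0$. Then $A_+>0$ on $[x_0,x_2)$ for $x_0$ close to $x_2$, and Theorem 2 gives $T<\infty$. ∎

## 4. Breakdown for 1 < b ≤ 2: simple hills

In this section and the next, $0<\beta\le1$ and $M_0$ is merely continuous.

Call a compact interval a *hill* if $M_0$ has equal values at its endpoints and strictly larger values inside. Define a *valley* in the same way, with strictly smaller values inside. Call a hill *simple* if it contains no valley. On a simple hill, $M_0$ is first nondecreasing and then nonincreasing. Condition (G) fails exactly when there is a hill.

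If a hill contains a valley, cut it at an interior point of that valley. Each of the two pieces then contains a hill. Repeating this gives the following alternative.

> If (G) fails, then either there is a simple hill, or there are four valleys with disjoint interiors.

This section treats the first case.

**Lemma 5.** *Suppose $\omega_0=M_0-M_0(\alpha)\ge0$ on $[\alpha,\alpha']$, and take $\theta_0=0$. Put*

$$F=YG=\int_0^tYu,\qquad K(t,\xi)=\max_{[0,t]}(|F|+Y)\ge1.$$

*Then $|\partial_\xi\log Y|\le3K$ and $|F_\xi|+|Y_\xi|\le7K^2$.*

*Proof.* Put $\gamma=2/\beta\ge2$ and $\Gamma=\int_0^tJu$. By (7),

$$\Gamma=\int_0^t\rho^{-\gamma}\dot F,\qquad J\rho\theta=\int_0^t\rho^{1-\gamma}\dot F.$$

Both weights are positive, nonincreasing, and equal to $1$ at $t=0$. Integration by parts gives $|\Gamma|\le K$ and $|J\rho\theta|\le K$. Hence

$$\int_0^t\beta\omega J|\theta|\le2K\int_0^t\dot\rho\,\rho^{-2}\le2K.$$

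By (8), $\partial_\xi\log Y=\Gamma-\int_0^t\beta\omega J\theta$. This proves the first bound.

By (9),

$$(YJE)^{\cdot}=\beta\omega J\theta F+\tfrac12(F^2+Y^2)(\rho^{-\gamma})^{\cdot}.$$

Since $E|_{t=0}=-\frac12$, we get $|YJE|\le3K^2$. The second bound now follows from

$$F_\xi=F\,\partial_\xi\log Y+YJE-\tfrac12\rho^{-\gamma}(F^2-Y^2).\qquad∎$$

**Proposition 6.** *If there is a simple hill $[a,a']$, then $T<\infty$.*

*Proof.* Let $[\eta,\eta']\subset(a,a')$ be the set on which $M_0|_{[a,a']}$ is maximal. By (4), $N_-\ge0$ on $(a,\eta']$ and $N_+\ge0$ on $[\eta,a')$. With $\Gamma=\int_0^tJu$, (5) gives

$$Jc_--\Gamma\le c_-|_{t=0}\ \text{ on }(a,\eta'],\qquad Jc_++\Gamma\le c_+|_{t=0}\ \text{ on }[\eta,a'). \tag{12}$$

*Step 1: a narrow top forces breakdown.* Take $\alpha\in(a,\eta)$ and $\alpha'\in(\eta',a')$ with $M_0(\alpha)=M_0(\alpha')$. Put $K_0=\max\{c_-(0,\alpha),c_+(0,\alpha')\}$. We claim that

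$$28K_0(\alpha'-\alpha)<1\quad\Longrightarrow\quad T\le\frac{2(2K_0)^\beta}{\beta\,(M_0(\eta)-M_0(\alpha))}. \tag{13}$$

Use Lemma 5 on $[\alpha,\alpha']$. At both endpoints $\omega_0=0$, so $Y=J$ and $F=\Gamma$ there. By (12), $Y-F\le K_0$ at $\alpha$ and $Y+F\le K_0$ at $\alpha'$.

Integrating in $\xi$ from each endpoint, we find that $\bar K(t)=\max_\xi K$ satisfies

$$\bar K\le K_0+7(\alpha'-\alpha)\bar K^2.$$

The function $\bar K$ is continuous and starts at $1$, so it never reaches $2K_0$. Now (10) gives (13).

If $\eta=\eta'$, we are done. From now on assume $\eta<\eta'$ and, for a contradiction, $T=\infty$. All constants below are independent of $t$.

By (12), $|\Gamma|$ and $Jc_\pm$ are bounded on $[\eta,\eta']$. Lemma 5 with $\omega_0=0$ then shows that $J(t,\eta)$ and $J(t,\eta')$ are comparable. Put $\Sigma(t)=1+S(t,\eta)$. Since $J(t,\eta)$ is bounded, $\Sigma\to\infty$.

*Step 2: $N_-(t,\eta)$ and $N_+(t,\eta')$ are at least $\dot\Sigma/(C\Sigma)$.* Fix a small $\delta>0$, and let $\varepsilon=M_0(\eta)-M_0(\eta-\delta)\in(0,1]$. Given $t$, choose $\alpha\in[\eta-\delta,\eta)$ with

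$$M_0(\eta)-M_0(\alpha)=\varepsilon/\Sigma(t),$$

and use Lemma 5 on $[\alpha,\eta]$.

At $\eta$ we have $\rho\le2$ up to time $t$. Since $Y=\rho^\gamma J$ and $F=\int\rho^\gamma\dot\Gamma$, it follows that $K(t,\eta)\le K_1$, with $K_1$ independent of $t$ and $\delta$.

By Lemma 5, $1/K$ is $7$-Lipschitz in $\xi$. So $K\le2K_1$ on $[\alpha,\eta]$ if $14K_1\delta\le1$. On that interval,

$$J\le Y\le e^{6K_1\delta}\,Y(t,\eta)\le2^{\gamma+1}J(t,\eta).$$

Let $r=r_-(t,\eta)$. Since $Jc_-$ is bounded at $\eta$, for small $\delta$ we obtain

$$q(\eta)-q(\alpha)\le\tanh(r/2)\le\min(1,r/2).$$

Therefore $\sinh r_-\ge\frac14\sinh r$ on $[\alpha,\eta]$. By (4),

$$N_-(t,\eta)\ge\frac14\int_\alpha^\eta J^{-\beta}dM_0\ge\frac{J(t,\eta)^{-\beta}}{C\Sigma}=\frac{\dot\Sigma}{C\Sigma}.$$

The bound for $N_+$ follows by reflection and the comparability of $J(t,\eta)$ and $J(t,\eta')$.

*Step 3: the top becomes narrow.* Let

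$$\ell(t)=\frac12\int_\eta^{\eta'}(c_-+c_+)\,dx.$$

By (5),

$$\dot\ell=-\frac12\int_\eta^{\eta'}(c_-N_-+c_+N_+)\,dx\le0.$$

On $[\eta,\eta']$, the products $N_\pm\sinh r_\pm$ are constant in $\xi$, and $|\partial_x\log\sinh r_\pm|\le c_\pm$. So Step 2 gives $N_\pm\ge e^{-2\ell(0)}\dot\Sigma/(C\Sigma)$ on this interval. Since $\Sigma\to\infty$, we conclude that $\ell\to0$.

Put $L=q(\eta')-q(\eta)$. Then

$$e^\ell\ge\frac{\sinh((r+L)/2)}{\sinh(r/2)}\ge1+\tfrac12L\,c_-(t,\eta),$$

and likewise $e^\ell\ge1+\frac12L\,c_+(t,\eta')$. So at some late time, $28L\max\{c_-(t,\eta),c_+(t,\eta')\}<1$.

Restart the solution at that time. By (4), $M$ has the same monotonicity on $[a,a']$ and the same set of maximum points, which is all that Step 1 uses. Thus (13) applies with $\alpha,\alpha'$ close to the top. This contradicts $T=\infty$. ∎

## 5. Breakdown for 1 < b ≤ 2: valleys

We now also allow $a=-\infty$. In that case we replace $\psi(r_-)$ by $e^{\beta q}$ and set $c_-=1$, $u_a=0$ and $N_-=u-u_x$. Identity (5) still holds. The case $a'=+\infty$ is the reflection.

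The next inequality needs no sign assumption on the momentum.

**Lemma 7.** *Let $(A,N,c)$ be $(A_-,N_-,c_-)$ or $(A_+,N_+,c_+)$, and put $\tau=c^{-2}\in(0,1]$. For every real $\mu$,*

$$\dot A+\beta(u_x+\mu N)A\ge\beta\,Q(\mu,\tau)A^2, \tag{14}$$

*where*

$$Q(\mu,\tau)=\mu-\tfrac12-\tfrac14\mu^2\big(1+(1-\beta)\tau\big)\ \ge\ \tfrac\beta4\mu^2-\tfrac12(1-\mu)^2.$$

*In particular, at a fixed label, positivity of $A$ persists in time.*

*Proof.* By reflection it suffices to treat $A_-$. We have

$$\psi_x=\beta c\psi,\qquad \dot\psi=\beta c(u-u_a)\psi,\qquad \dot c=c_x(u-u_a).$$

The function $H=u_x+A$ is $C^1$ in $\xi$, with $H_x=u-\beta cA$. Substituting $u_x=H-A$ in (3) gives

$$d\dot M=\beta\left[\tfrac12d(A^2)-H\,dM+\beta cA^2dx\right].$$

Put $g=c(u-u_a)-H$. By (5), $g_x=c(\beta A-N)$. Differentiating $\psi A=\int_a^\xi\psi\,dM$ in time, we obtain

$$(\psi A)^{\cdot}=\beta\int_a^\xi g\,d(\psi A)+\frac\beta2\int_a^\xi\psi\,d(A^2)+\beta^2\int_a^\xi\psi cA^2dx.$$

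Integrate the first two terms by parts. The boundary terms at $a$ vanish, because $\psi\to0$ there while $g,A,N$ stay bounded. The result is

$$\dot A+\beta u_xA+\frac\beta2A^2=\frac\beta\psi\int_a^\xi\psi cA\Big(N-\frac\beta2A\Big)dx. \tag{15}$$

The function $w=N-A$ is $C^1$ in $\xi$, with $w_x=c\,[\beta A-\frac12(1+\tau)N]$. Set

$$k=\frac1{1+(1-\beta)\tau},\qquad \sigma=2k-1\in\Big[\frac\beta{2-\beta},\,1\Big].$$

Using $k_x\le0$ and $k(1+\tau)-1=\beta k\tau$, we find

$$\psi cA\Big(N-\frac\beta2A\Big)-(\psi kw^2)_x\ge\psi c\Big[\Big(1-\frac\beta2\Big)N^2+\beta(k\tau-\sigma)Nw+\frac\beta2\sigma w^2\Big].$$

This quadratic form is nonnegative, because $\beta^2(k\tau-\sigma)^2\le\beta^2\le\beta(2-\beta)\sigma$.

So the right side of (15) is at least $\beta kw^2$. Add $\beta\mu NA=\beta\mu(A^2+wA)$ and minimize over $w$ to get (14). ∎

**Lemma 8.** *Let $[a,a']$ be a valley and put $L=q(a')-q(a)$. Then $A_-(t,a')$ and $A_+(t,a)$ are positive, the product*

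$$\Pi=A_-(t,a')\,A_+(t,a)\,\psi(L)$$

*is nondecreasing, and $\int_0^T\sinh^{-\beta}(L/2)\,dt<\infty$.*

*Proof.* Positivity at $t=0$ follows by integrating by parts, and it persists by Lemma 7. By (5),

$$(u_x+N_-)(a')+(u_x+N_+)(a)=2\,\frac d{dt}\log\sinh(L/2).$$

Now (14) with $\mu=1$ gives

$$\dot\Pi\ge\tfrac{\beta^2}4\big(A_-(a')+A_+(a)\big)\Pi\ge\tfrac{\beta^2}2\sinh^{-\beta}(L/2)\,\Pi^{3/2}.$$

So the integral is at most $4\beta^{-2}\Pi(0)^{-1/2}$. ∎

For a periodic solution $L$ is bounded, so a single valley forces $T<\infty$. It remains to treat $u_0\in\kappa+H^s(\mathbb R)$. Put

$$\Phi=\int_{-\infty}^\xi e^{\beta q}\,dM,\qquad \Psi=-\int_\xi^\infty e^{-\beta q}\,dM.$$

**Lemma 9.** *If $T=\infty$ and $[a,a']$ is a valley, then for all $t\ge0$ we have $\Phi\le0$ on $(-\infty,a]$ and $\Psi\le0$ on $[a',\infty)$.*

*Proof.* By reflection it suffices to treat $\Phi$. On $\xi\le a$, take $A_-=e^{-\beta q}\Phi$ and $N_-$ relative to $-\infty$. Take $A_+$, $N_+$, $c_+$ and $r=r_+$ relative to $a'$. Set

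$$D=\frac{1+c_+}2=\frac1{1-e^{-r}},\qquad \lambda=\frac{1-e^{-r}}2,\qquad \Omega_\pm=D^{-\beta}A_\pm.$$

By (5),

$$\dot D/D=-u_x-\lambda N_--(1-\lambda)N_+. \tag{16}$$

At a fixed time we use the coordinate $\zeta=(e^r-1)^\beta$, which increases towards the left. With $\phi=e^{-\beta q(a')}\Phi$ and $\chi=4^\beta\psi(r)A_+$, the definitions give

$$\Omega_-=\zeta\phi,\qquad \Omega_+=\chi/\zeta,\qquad d\chi=\zeta^2d\phi.$$

For continuous $f$, integration by parts shows that

$$f(\zeta_1)=\max_{[\zeta_0,\zeta_1]}f\quad\Longrightarrow\quad\int_{\zeta_0}^{\zeta_1}\zeta^2df\ge\zeta_0^2\big(f(\zeta_1)-f(\zeta_0)\big). \tag{17}$$

*Step 1: a minimization problem.* Suppose that $\Phi>0$ somewhere on $(-\infty,a]$ at a time $t_0$. Let $\zeta_0$ correspond to $a$, so that $\chi(\zeta_0)>0$ by Lemma 8. Choose $\zeta_1\ge\zeta_0$ with $\phi(\zeta_1)=\max_{[\zeta_0,\zeta_1]}\phi>0$. By (17), $\chi(\zeta_1)>0$.

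So the set $\{\xi\le a:\Omega_->0,\ \Omega_+>0\}$ is nonempty at time $t_0$. By Lemma 7 it is nonempty at all later times. On this set define

$$X_\pm=1/\Omega_\pm,\qquad Z=X_-X_++\tfrac\beta{16}X_+^2.$$

Extended by zero, $Z^{-1/2}$ is continuous and at most $\max(\Omega_-\Omega_+,0)^{1/2}$. As $\xi\to-\infty$ we have $\Omega_\pm\to\mp\kappa/\beta$, locally uniformly in $t$, so this bound tends to zero. Hence $Z_*(t)=\min_\xi Z$ is attained, positive and continuous for $t\ge t_0$.

*Step 2: $N_-\ge-A_+$ at a minimizer.* Let $\zeta_0$ now correspond to a minimizer $\xi_0$, and put $f=\phi+\Omega_+(\zeta_0)/\zeta$.

Suppose that $f>f(\zeta_0)$ somewhere in $\zeta>\zeta_0$. Choose such a point $\zeta_1$ as in (17). Then

$$\chi(\zeta_1)-\Omega_+(\zeta_0)\zeta_1=\int_{\zeta_0}^{\zeta_1}\zeta^2df>0.$$

So $\phi$, $\chi$ and $\Omega_+$ are all larger at $\zeta_1$ than at $\zeta_0$. This contradicts the minimality of $Z=(\phi\chi)^{-1}+\frac\beta{16}\Omega_+^{-2}$.

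Therefore $\phi\le f(\zeta_0)$ for $\zeta\ge\zeta_0$. Writing $x=q(\xi_0)$, this says that $e^{-\beta x}\Phi\le(A_-+A_+)(\xi_0)$ to the left of $\xi_0$. Hence, at $\xi_0$,

$$N_-=\int_{-\infty}^{\xi_0}e^{q-x}dM=A_--(1-\beta)\int_{-\infty}^{\xi_0}e^{(1-\beta)(q-x)}e^{-\beta x}\Phi\,dq\ge-A_+.$$

*Step 3: $Z_*$ reaches zero.* Direct calculation gives

$$Q(2\lambda,1)\ge\tfrac\beta4-e^{-r},$$

$$Q(2-2\lambda,c_+^{-2})=e^{-r}-\tfrac12e^{-2r}+\tfrac\beta4(1-e^{-r})^2\ge\tfrac\beta4.$$

Apply (14) to $A_-$ with $\mu=2\lambda$, and to $A_+$ with $\mu=2-2\lambda$. Together with (16), this gives

$$(X_-X_+)^{\cdot}\le-\beta D^\beta\left[\big(\tfrac\beta4-e^{-r}\big)X_++\tfrac\beta4X_-\right].$$

Next apply (14) to $A_+$ with $\mu=1-\lambda$, for which $Q\ge-\frac18$. At a minimizer, (16) and Step 2 give $\dot\Omega_+/\Omega_+\ge-\beta A_+$, that is, $\dot X_+\le\beta D^\beta$. Therefore, at a minimizer,

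$$\dot Z\le-\beta D^\beta\left[\tfrac\beta8(X_-+X_+)-e^{-r}X_+\right].$$

We have $X_-+X_+\ge\sqrt Z$, $X_+\le C\sqrt Z$ and $D\ge1$. Since $r\ge L$, we also have

$$D^\beta e^{-r}\le(De^{-r/2})^\beta\le\sinh^{-\beta}(L/2).$$

So the upper right Dini derivative of $\sqrt{Z_*}$ is at most

$$-\beta^2/16+C\sinh^{-\beta}(L/2).$$

The last term is integrable on $[0,\infty)$ by Lemma 8. This contradicts $Z_*>0$. ∎

**Necessity of (G) for $1<b\le2$.** By the alternative in Section 4 and Proposition 6, we may assume that there are four valleys $I_j=[a_j,a_j']$ with $a_j'\le a_{j+1}$. The periodic case is settled by Lemma 8, so we work on the line.

Suppose $T=\infty$. Lemma 9, applied to $I_4$ and $I_1$, gives $\Phi\le0$ and $\Psi\le0$ on $I_2\cup I_3$ for all time. By (14) with $\mu=1$,

$$\dot\Phi\ge\tfrac{\beta^2}4e^{-\beta q}\Phi^2,\qquad \dot\Psi\ge\tfrac{\beta^2}4e^{\beta q}\Psi^2.$$

So for $j=2,3$, the quantities $\max_{I_j}|\Phi|$ and $\max_{I_j}|\Psi|$ are nonincreasing, and

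$$\max_{I_j}|\Phi|\le\frac{C}{\int_0^te^{-\beta q(a_j')}},\qquad \max_{I_j}|\Psi|\le\frac C{\int_0^te^{\beta q(a_j)}}. \tag{18}$$

Now take $A_\pm$ relative to the endpoints of $I_j$. Since $e^{-\beta r}\psi(r)$ is increasing, integration by parts gives

$$A_-(a_j')\le e^{-\beta q(a_j')}\max_{I_j}|\Phi|,\qquad A_+(a_j)\le e^{\beta q(a_j)}\max_{I_j}|\Psi|.$$

As $\psi(L)\le e^{\beta L}$, Lemma 8 yields

$$0<\Pi(0)\le\max_{I_j}|\Phi|\cdot\max_{I_j}|\Psi|.$$

Thus neither maximum tends to zero, and all the integrals in (18) converge as $t\to\infty$. But $q(a_2')\le q(a_3)$, so $e^{-\beta q(a_2')}+e^{\beta q(a_3)}\ge2$. This is a contradiction. ∎

## 6. Global existence under (G)

Let $b>1$ and $u_0\ne0$, and assume (G). We return to Eulerian variables. No integrability of $m_0$ on $\mathbb R$ is assumed.

By (4), $m(t)$ is a measure without atoms, and $|m|=\sigma m$, where $\sigma=\operatorname{sgn}(x-q_*)$ and $q_*=q(t,x_*)$. If $x_*$ is infinite, then $\sigma$ is constant and the term at $q_*$ below is absent. On compact time intervals, the mass of $|m|$ on unit intervals is uniformly bounded, because $u$ and $u_x$ are bounded.

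Put $p=\frac12e^{-|x|}$ and $\varrho=p*|m|$. Then

$$|u|\le\varrho,\qquad |u_x|\le\varrho,\qquad |\varrho_x|\le\varrho.$$

So it suffices to bound $\varrho$.

From (4) and $u_xm=\frac12(u^2-u_x^2)_x$ we obtain

$$\varrho_t+f_x=\beta\,(u^2-u_x^2)(q_*)\,p(x-q_*),\qquad f=p*\Big(u|m|+\frac\beta2\sigma(u^2-u_x^2)\Big).$$

The right side of the first equation is nonpositive, because at $x=q_*$

$$u-u_x=\int_{-\infty}^xe^{y-x}m\le0\le\int_x^\infty e^{x-y}m=u+u_x.$$

With $B=\|\varrho(0)\|_\infty$ and $\Lambda=\int_0^tf$, we therefore have

$$0\le\varrho\le B-\Lambda_x,\qquad |f|\le\|\varrho\|_\infty\Big(\varrho+\frac\beta2\,p*\varrho\Big). \tag{19}$$

Fix $t<T$ and let $\bar\Lambda=\max\{B,\sup_{[0,t]\times\mathbb R}|\Lambda|\}$. By (19), up to time $t$ the integral of $\varrho$ over any interval of length $R$ is at most $BR+2\bar\Lambda$.

First take $R=\bar\Lambda/(2B)$. The averages of $\varrho$ and $p*\varrho$ over such intervals are at most $5B$. So the averages of $|\Lambda|$ are at most $5bB\int_0^t\|\varrho\|_\infty$. Since $\Lambda_x\le B$, comparison with the averages to the left and to the right of a point gives

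$$|\Lambda|\le\tfrac12\bar\Lambda+5bB\int_0^t\|\varrho\|_\infty.$$

Hence $\bar\Lambda\le B+10bB\int_0^t\|\varrho\|_\infty$.

Now take $R=1$ and use $|\varrho_x|\le\varrho$:

$$\|\varrho(t)\|_\infty\le e\,(B+2\bar\Lambda)\le3eB+20ebB\int_0^t\|\varrho\|_\infty.$$

By Grönwall's inequality, $\|u\|_{W^{1,\infty}}$ is bounded on bounded time intervals, so $T=\infty$. This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 3

Take an even $\chi\in C_c^\infty(-2,2)$ that is nonincreasing on $[0,\infty)$ and equals $2-x^2$ on $[-1,1]$. Take $\zeta\in C_c^\infty$ equal to $1$ on $[-2,2]$. Put

$$g=\sum_{j=j_0}^{j_1}j^{-1}\chi(2^jx),\qquad \varphi=-\zeta\int_0^xg.$$

The standard atomic estimate gives $\|g\|_{B^1_{1,r}}\le C\|(j^{-1})_{j\ge j_0}\|_{\ell^r}$. Since $B^2_{1,r}\subset B^{1+1/p}_{p,r}$, the norm of $\varphi$ is below $\varepsilon$ for large $j_0$, uniformly in $j_1$.

On $I=[-2^{-j_0},2^{-j_0}]$, the momentum of $v+\varphi$ is $g'+(\varphi+v-v'')$. The term in parentheses is uniformly bounded, and its derivative is $O(\log j_1)$. For $j_0\le j\le j_1$ we have $|g'|\ge2^j/j$ on $2^{-j-1}\le|x|\le2^{-j}$. On $|x|\le2^{-j_1}$ we have $g''\le-4^{j_1}/j_1$. So for large $j_0$, the momentum on $I$ is first positive and then negative, with a single zero $x_0$, and $|x_0|\le2^{-j_1}$.

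Fix $j_0$ and let $j_1\to\infty$. On $I$ we have $M_0=g+O(1)$. Thus $M_0(x_0)\to\infty$, while $M_0$ stays bounded on $I$ outside any fixed neighbourhood of $0$.

For $b\ge2$, Theorem 2 on $I$ gives $T\to0$. For $b<2$, apply (13) on $I$ with $M_0(\alpha)=M_0(\alpha')=\frac12M_0(x_0)$. Then $\alpha,\alpha'\to0$ and $K_0$ stays bounded, so again $T\to0$. ∎
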